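\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}

\title{Disconnected minimizers of the fractional perimeter in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the minimality of the axially symmetric nonlocal Lawson cone of Dávila, del Pino, and Wei, which has two sheets and no classical counterpart. We show that, as the dimension $N$ tends to infinity, this cone minimizes the fractional $s$-perimeter for all $s$ below $1-\frac{\pi^2+o(1)}{4N}$, and that the constant $\pi^2/4$ is sharp. For every $s\in(0,1)$ and in large dimension, we also find minimizing cones with any prescribed number of sheets, a minimizing catenoid, and a smooth entire minimizer whose boundary has two components. In particular, the connectedness theorem of Bombieri and Giusti fails for every fractional perimeter.
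\end{abstract}

\section{Introduction}

Consider a measurable set $E\subset\R^N$, $N\geq3$, and its fractional perimeter in a ball $B$,
\begin{align*}
P_s(E;B):=L_s(E\cap B,E^c)+L_s(E\setminus B,E^c\cap B),\qquad L_s(A,A'):=\int_A\int_{A'}\frac{dz\,dx}{|x-z|^{N+s}},
\end{align*}
where $s\in(0,1)$. Following \cite{CRS10}, $E$ is a \emph{minimizer in $B$} if $P_s(E;B)\leq P_s(F;B)$ whenever $F\setminus B=E\setminus B$. It is a \emph{minimizer} if this holds in every ball, and a \emph{strict minimizer} if, in addition, equality forces $|E\triangle F|=0$. Minimizers are \emph{stationary}, that is, the nonlocal mean curvature
\begin{align*}
H_s[E](x):=\text{p.v.}\int_{\R^N}\frac{\chi_{E^c}(z)-\chi_E(z)}{|x-z|^{N+s}}\,dz
\end{align*}
vanishes at the smooth points of $\partial E$.

In this paper, we ask whether a minimizer can consist of several separate sheets. There are two reasons to do so. The first is that this is impossible for the classical perimeter: by a theorem of Bombieri and Giusti \cite{BG72}, the regular part of an entire area-minimizing boundary is connected, in every dimension. The second is the problem of deciding which of the known stationary cones occur as singularities of minimizers. Dávila, del Pino, and Wei \cite{DPW18} showed that, for each splitting $\R^N=\R^{m}\times\R^{N-m}$, exactly one of the cones $\{|y|<\alpha|x'|\}$, $\alpha>0$, is stationary. The stability ranges of these \emph{nonlocal Lawson cones} were determined in \cite{GQWZ26}. Minimality is known for the Simons cone in $\R^8$, for $s$ near $1$ by \cite{NP26} and for all $s$ by \cite{PW26}, and for the cone of type $(4,3)$ in $\R^7$ when $s$ is small, by \cite{P26}; see also \cite{R7}. In the opposite direction, minimizing cones are flat for $N\leq3$ \cite{SV13,T26}, and for $N\leq7$ if $s$ is near $1$ \cite{CV13}. All these examples have a connected regular part.

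Our first object is the only Lawson cone whose regular part is disconnected,
\begin{align*}
\cC_{N,s}:=\{(x',y)\in\R^{N-1}\times\R\::\:|y|<\alpha_{N,s}|x'|\},
\end{align*}
where $\alpha_{N,s}>0$ is the unique slope which makes it stationary. Its two sheets are kept in equilibrium by their mutual interaction. For fixed $N$, they collapse onto a hyperplane as $s\to1^-$, at the rate $\sqrt{1-s}$ \cite{DPW18}. Thus there is no classical minimizer from which to perturb, and, as far as we know, it was open whether $\cC_{N,s}$ is a minimizer for any pair $(N,s)$. The next result gives an asymptotically sharp answer.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $N_\eps$ such that the following holds for all $N\geq N_\eps$ and $s\in(0,1)$.
\begin{enumerate}
\item[(i)] If $N(1-s)\geq\frac{\pi^2}{4}+\eps$, then $\cC_{N,s}$ is a strict minimizer.
\item[(ii)] If $N(1-s)\leq\frac{\pi^2}{4}-\eps$, then $\cC_{N,s}$ is not a minimizer.
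\end{enumerate}
\end{theorem}

Note that $N_\eps$ does not depend on $s$, so (i) includes arbitrarily small orders. The value $\pi^2/4$ has the following heuristic explanation. At scale $1/N$ around $\{|x'|=1\}$, the volume element $|x'|^{N-2}$ becomes an exponential weight on the meridian plane, and the two sheets become parallel lines at distance $2N\alpha_{N,s}$. The nonhorizontal geodesics of this weight are the translates of the grim reaper curve, whose width is $\pi$. They provide a cheaper way to join the two lines exactly when $2N\alpha_{N,s}<\pi$. On the other hand, $N\alpha_{N,s}^2$ behaves like $1-s$ when $s$ is close to $1$, see Lemma~\ref{lem:aperture}.

To prove (i), we foliate both sides of the cone by the level sets of a homogeneous function whose degree is comparable to $N$. This is in the spirit of Lawlor's criterion \cite{L91} and of the subcalibrations in \cite{DP09}, and we conclude with the nonlocal calibration of \cite{C20,P20}. The difficulty is the sign of the nonlocal mean curvature of the leaves, since it tends to zero as they approach the cone, and every error has to vanish at the same rate. We write the kernel as a mixture of Gaussians and compare leaf and cone at each Gaussian scale. The parameter $s$ then enters only through the weight given to each scale.

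The same barriers apply to cones with more sheets. For $\alpha_1<\dots<\alpha_k$ and $\alpha_{k+1}:=\infty$, we call
\begin{align}\label{layered}
E=\bigcup_{i\text{ odd}}\{(x',y)\::\:x'\neq0,\ \alpha_i<y/|x'|<\alpha_{i+1}\}
\end{align}
a \emph{cone with $k$ sheets} and slopes $\alpha_1,\dots,\alpha_k$.

\begin{theorem}\label{thm:many}
Let $s\in(0,1)$ and $k\geq2$. For all sufficiently large $N$, there is a cone with $k$ sheets in $\R^N$ which is a strict minimizer.
\end{theorem}

The sheets of these cones still meet at the vertex. Our last result shows that minimizers can also be disconnected in the absence of singularities.

\begin{theorem}\label{thm:smooth}
Let $N$ and $s$ be as in Theorem~\ref{thm:main} (i). There are two axially symmetric minimizers in $\R^N$ with smooth boundary, both of which blow down to a side of $\partial\cC_{N,s}$. The boundary of the first one is homeomorphic to $\Sp^{N-2}\times\R$. The boundary of the second one has two connected components, each homeomorphic to $\R^{N-1}$.
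\end{theorem}

Stationary surfaces of these two types were constructed in \cite{DPW18} for $N=3$ and $s$ near $1$. We obtain ours by adapting the construction of Hardt and Simon \cite{HS85}.

Our proofs argue by contradiction along sequences and give no value for $N_\eps$. It remains open to find the first dimension in which $\cC_{N,s}$ is a minimizer for some $s$, and to decide whether the set of such $s$ is an interval.

Section~\ref{sec:not} introduces the Gaussian representation of $L_s$ and $H_s$. Section~\ref{sec:aux} collects a calibration lemma and the estimates for $\alpha_{N,s}$. The barriers and the proof of Theorem~\ref{thm:main} are in Section~\ref{sec:main}, and Theorems~\ref{thm:many} and~\ref{thm:smooth} are proved in Section~\ref{sec:other}.

\section{Notation}\label{sec:not}

We put $m:=N-1$, write $x=(x',y)\in\R^m\times\R$, and let $e$ be the first basis vector of $\R^m$. The ball of radius $r$ centered at $0$ is $B_r$. Sets that differ by a null set are identified, and boundaries are understood in the measure-theoretic sense.

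Let $\bG=(\bG',G)$ be a standard Gaussian vector in $\R^m\times\R$ and let $G_1:=\bG'\cdot e$. We denote by $\varphi$ and $\Phi$ the density and the distribution function of $G$, and we set
\begin{align*}
\varphi_0:=\varphi(0)=\E\,G_+,\qquad \Phi_0:=\Phi-\tfrac12,\qquad R:=|e+\tau\bG'|\quad\text{for }\tau>0.
\end{align*}
The function $\Phi_0$ is odd, and it is concave on $[0,\infty)$. The variables $R$ and $G$ are independent.

By scaling, the integral of the density of $\tau\bG$ at $z$ against $\tau^{-1-s}d\tau$ is a constant multiple of $|z|^{-N-s}$. Hence there is $\kappa=\kappa(N,s)>0$ such that
\begin{align}
L_s(A,A')&=\kappa\int_0^\infty\int_A\Pb(x+\tau\bG\in A')\,dx\,\frac{d\tau}{\tau^{1+s}},\label{subL}\\
H_s[E](x)&=2\kappa\int_0^\infty\Big(\frac12-\Pb(x+\tau\bG\in E)\Big)\frac{d\tau}{\tau^{1+s}}.\label{subH}
\end{align}
Formula \eqref{subH} holds if $\partial E$ is of class $C^2$ near $x\in\partial E$. Indeed, the integral defining $H_s$ converges absolutely after subtracting the tangent half-space.

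\section{Auxiliary lemmas}\label{sec:aux}

\subsection{A calibration lemma}

The following is a one-sided version of the calibration in \cite{C20,P20}.

\begin{lemma}\label{lem:cal}
Let $w:\R^N\to\R$ be measurable with null level sets, let $D:=\{w>0\}$, and let $A\subset D$ be bounded, with $|A|>0$ and $L_s(A,D^c)<\infty$. Assume that, for every $\lambda>0$, the set $A_\lambda:=(A\cap\{w>\lambda\})\setminus B_\lambda$ is relatively compact in an open set where $w$ is $C^2$ and $\nabla w\neq0$. If
\begin{align*}
h(x):=H_s[\{w>w(x)\}](x)<0\qquad\text{for a.e. }x\in A,
\end{align*}
then $L_s(A,D^c)<L_s(A,D\setminus A)$.
\end{lemma}

\begin{proof}
We may assume that $L_s(A,D\setminus A)<\infty$. Uniformly for $x\in A_\lambda$,
\begin{align*}
h(x)=\lim_{r\to0}\int_{|x-z|>r}\frac{\operatorname{sign}(w(x)-w(z))}{|x-z|^{N+s}}\,dz.
\end{align*}
Integrate over $x\in A_\lambda$. The points $z\in A_\lambda$ do not contribute, by antisymmetry. If $w(z)\leq\lambda$, and in particular if $z\in D^c$, the sign is positive. Every other $z$ lies in $B_\lambda$ or in $D\setminus A$. Therefore
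\begin{align*}
\int_{A_\lambda}h\,dx\geq L_s(A_\lambda,D^c)-L_s(A,D\setminus A)-L_s(B_\lambda^c,B_\lambda).
\end{align*}
The last term is $O(\lambda^{N-s})$, and we conclude by monotone convergence as $\lambda\to0$.
\end{proof}

If $P_s(E;B)<\infty$, $F\setminus B=E\setminus B$, $A^-:=E\setminus F$, and $A^+:=F\setminus E$, then
\begin{equation}\label{difference}
\begin{aligned}
P_s(F;B)-P_s(E;B)={}&\big[L_s(A^-,E\setminus A^-)-L_s(A^-,E^c)\big]\\
&+\big[L_s(A^+,E^c\setminus A^+)-L_s(A^+,E)\big]+2L_s(A^-,A^+).
\end{aligned}
\end{equation}
So a cone $E=\{w>0\}$ as in \eqref{layered} is a strict minimizer if Lemma~\ref{lem:cal} applies to $w$ and to $-w$, for all bounded subsets of positive measure of $E$ and of $E^c$, respectively.

\subsection{Asymptotic estimates}

\begin{lemma}\label{lem:moments}
If $0<p<m-2$, then $\E R^{-p}\leq(1+(m-2-p)\tau^2)^{-p/2}$.
\end{lemma}

\begin{proof}
Let $u(\tau^2):=\E R^{-p}$. Since $\Delta|x'|^{-p}=-p(m-2-p)|x'|^{-p-2}$ in the sense of distributions in $\R^m$, the heat equation and Jensen's inequality give $u'\leq-\frac p2(m-2-p)u^{1+2/p}$. Thus $(u^{-2/p})'\geq m-2-p$, and $u(0^+)=1$.
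\end{proof}

Let $\alpha>0$ and $\beta:=\sqrt m\,\alpha$. By \eqref{subH}, the nonlocal mean curvature of $\{|y|<\alpha|x'|\}$ at $(e,\alpha)$ equals $2\kappa m^{s/2}(T_2-T_1)$, where
\begin{align*}
T_1:=m^{-\frac s2}\int_0^\infty\E\,\Phi_0\Big(\frac{\alpha(R-1)}\tau\Big)\frac{d\tau}{\tau^{1+s}},\qquad
T_2:=m^{-\frac s2}\int_0^\infty\Pb\Big(G>\frac{\alpha(R+1)}\tau\Big)\frac{d\tau}{\tau^{1+s}}.
\end{align*}
Set $Q:=\frac{R-1}{\tau}-G_1\geq0$. Since $\E R\leq\sqrt{1+m\tau^2}$, we have $\E Q\leq\min\{\frac{m\tau}2,\sqrt m\}$. Moreover,
\begin{align}\label{T1int}
\E\,\Phi_0\Big(\frac{\alpha(R-1)}\tau\Big)=\E\big[\Phi(\alpha G_1+\alpha Q)-\Phi(\alpha G_1)\big]\in[0,\varphi_0\alpha\,\E Q].
\end{align}
The function $u\mapsto\Pb(G>u)$ is convex and decreasing on $[0,\infty)$, and $\E(R+1)\leq2+\sqrt m\,\tau$. So the probability in $T_2$ is at least $\Pb(G-\beta>2\alpha/\tau)$. Integrating in $\tau$,
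\begin{align}\label{Tbounds}
T_1\leq\varphi_0\beta\Big(\frac1{2(1-s)}+\frac1s\Big),\qquad T_2\geq\frac{\E(G-\beta)_+^s}{s(2\beta)^s}.
\end{align}
Similarly, the inequalities $R+1\geq\max\{1,\tau|\bG'|\}$ and $R+1\geq2+\tau G_1$ give
\begin{align}\label{T2up}
T_2\leq\frac{\E\big[G^s;\,G>\alpha|\bG'|\big]}{s\beta^s},\qquad T_2\leq\frac{\E(G-\alpha G_1)_+^s}{s(2\beta)^s}.
\end{align}

\begin{lemma}\label{lem:sign}
The nonlocal mean curvature of $\{|y|<\alpha|x'|\}$ is positive if $\alpha<\alpha_{N,s}$ and negative if $\alpha>\alpha_{N,s}$.
\end{lemma}

\begin{proof}
The difference $T_2-T_1$ is continuous in $\alpha$ and, by \cite{DPW18}, vanishes only at $\alpha_{N,s}$. It is positive for small $\alpha$, by \eqref{Tbounds}. As $\alpha\to\infty$, we have $T_2\to0$ by \eqref{T2up}, while \eqref{T1int} tends to $\Pb(R>1)-\frac12>0$. Fatou's lemma shows that $T_2-T_1<0$ for large $\alpha$.
\end{proof}

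\begin{lemma}\label{lem:aperture}
Let $N_n\to\infty$, $s_n\in(0,1)$, and $\beta_n:=\sqrt{N_n-1}\,\alpha_{N_n,s_n}$. Then $(\beta_n)$ is bounded and $\beta_n\geq c(1-s_n)$ for a universal $c>0$. If $s_n\to1$, then $\beta_n^2/(1-s_n)\to1$.
\end{lemma}

\begin{proof}
We omit the index $n$. Since $T_1=T_2$, \eqref{Tbounds} yields
\begin{align}\label{betalow}
\E(G-\beta)_+^s\leq\varphi_0\,2^s\beta^{1+s}\,\frac{2-s}{2(1-s)}.
\end{align}
If $\beta\leq1$, the left-hand side is at least $\Pb(G>2)$, and so $\beta\geq c(1-s)$.

Suppose that $\beta\to\infty$ along a subsequence. As $|\bG'|/\sqrt m\to1$ in probability, the first bound in \eqref{T2up} gives $sT_2\to0$. For $\tau\geq8/\sqrt m$ we have $\frac{R-1}\tau\geq|\bG'|-\frac{\sqrt m}4$, so \eqref{T1int} tends to $\frac12$ uniformly in these $\tau$. Hence $\liminf sT_1\geq\frac1{16}$, a contradiction. Thus $\beta$ is bounded and $\alpha\to0$.

Now let $s\to1$. Along any sequence of values of $\tau$ with $\sqrt m\,\tau\to0$,
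\begin{align*}
\frac Q{m\tau}=\frac{|\bG'|^2-G_1^2}{m(R+1+\tau G_1)}\to\frac12,\qquad \alpha G_1\to0,\qquad \alpha Q\to0\qquad\text{in probability.}
\end{align*}
By Fatou's lemma, \eqref{T1int} is at least $(\frac12-o(1))\varphi_0\alpha m\tau$, uniformly for $\sqrt m\,\tau\leq1-s$. Since $(1-s)^{1-s}\to1$, the second bound in \eqref{T2up} gives
\begin{align*}
(1-o(1))\frac{\varphi_0\beta}{2(1-s)}\leq T_1=T_2\leq(1+o(1))\frac{\varphi_0}{2\beta^s}.
\end{align*}
So $\beta^{1+s}\leq(1+o(1))(1-s)$. In particular $\beta\to0$, and \eqref{betalow} gives the reverse inequality. The claim follows because $(1-s)^{\frac2{1+s}-1}\to1$.
\end{proof}

\section{The cone with two sheets}\label{sec:main}

\subsection{A criterion for minimality}

We prove a criterion for any number of sheets, so that it can be used again in Section~\ref{sec:other}.

\begin{proposition}\label{prop:crit}
Let $k\geq2$, $N_n\to\infty$, and $s_n\in(0,1)$ with $s_n\to s_*\in[0,1]$. Let $E_n\subset\R^{N_n}$ be a cone with $k$ sheets which is stationary for the order $s_n$. Assume that its slopes tend to zero, and let $\delta_n$ be the least distance between two of them. Suppose that one of the following holds:
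\begin{enumerate}
\item[(a)] $s_*=1$ and $\liminf N_n\delta_n>\pi$;
\item[(b)] $s_*>0$ and $N_n\delta_n\to\infty$;
\item[(c)] $E_n=\cC_{N_n,s_n}$ and $N_n\delta_n\to\infty$.
\end{enumerate}
Then $E_n$ is a strict minimizer for all sufficiently large $n$.
\end{proposition}

Until the end of its proof we work under these assumptions, take $n$ large, and usually omit the index $n$.

\subsubsection{The barriers}

Fix $b\in(1,2]$ such that $\liminf N_n\delta_n>b\pi$. Constants $c,C>0$ may depend on $b$ and $k$. Let
\begin{align*}
\gamma:=\frac mb,\qquad a_i:=\gamma\alpha_i,\qquad \ell_i:=\frac{a_{i+1}-a_i}\pi,\qquad \ell:=\min_{1\leq i<k}\ell_i.
\end{align*}
Then $\ell\geq1$, and $\ell\to\infty$ in cases (b) and (c). Define $\psi:\R\to\R$ by
\begin{align*}
|\psi(\eta)|:=\begin{cases}
a_1-\eta,&\eta\leq a_1,\\
\ell_i\sin\big((\eta-a_i)/\ell_i\big),&a_i\leq\eta\leq a_{i+1},\quad 1\leq i<k,\\
\eta-a_k,&\eta\geq a_k,
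\end{cases}
\end{align*}
with positive sign on $(a_i,a_{i+1})$ for odd $i\leq k$ and negative sign on the other intervals. Then
\begin{align}\label{psidist}
\frac2\pi\min_i|\eta-a_i|\leq|\psi(\eta)|\leq\min_i|\eta-a_i|.
\end{align}
The function
\begin{align*}
w(x',y):=|x'|^\gamma\,\psi\Big(\frac{\gamma y}{|x'|}\Big),
\end{align*}
extended by zero to $\{x'=0\}$, is continuous and homogeneous of degree $\gamma$. It is smooth with nonzero gradient in $\{w\neq0\}$, and $E=\{w>0\}$. By Lemma~\ref{lem:cal} and \eqref{difference}, it suffices to show that
\begin{align}\label{goal}
H_s[\{w>w(x)\}](x)<0\qquad\text{whenever }w(x)>0,
\end{align}
and the same for $-w$. The argument below applies without change to $(-\psi,-w,E^c)$, so we only treat \eqref{goal}.

By scaling and rotation, we may take $x=(e,\eta/\gamma)$ with $\lambda:=\psi(\eta)>0$. Let $a$ be a zero of $\psi$ closest to $\eta$. After a reflection in $y$, we may assume that $a<\eta$. Put
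\begin{align*}
d:=\eta-a\in[\lambda,2\lambda],\qquad \mu:=\min\{\lambda,1\},\qquad x_0:=(e,a/\gamma)\in\partial E,\qquad F:=\{w>\lambda\}.
\end{align*}
For $t>0$ and $\tau=t/\gamma$, define
\begin{align*}
D(t)&:=\Pb(x+\tau\bG\in F)-\Pb(x_0+\tau\bG\in E)\\
&\phantom{:}=\Pb\Big(\psi\Big(\frac{\eta+tG}R\Big)>\lambda R^{-\gamma}\Big)-\Pb\Big(\psi\Big(\frac{a+tG}R\Big)>0\Big).
\end{align*}
Since $H_s[E](x_0)=0$, formula \eqref{subH} shows that \eqref{goal} is equivalent to
\begin{align}\label{goal2}
\int_0^\infty D(t)\frac{dt}{t^{1+s}}>0.
\end{align}

We describe $R$ through the identity
\begin{align*}
R=\Big(1+\frac{2\xi}\gamma\Big)^{\frac12},\qquad\text{where}\quad\xi:=tG_1+\frac{t^2}2X,\quad X:=\frac{|\bG'|^2}\gamma.
\end{align*}
Here $\E X=b$, and $X\to b$ in $L^p$ for every $p<\infty$. For fixed $M\geq1$, let $\Omega_M:=\{|\xi|\leq M\}$. As functions of $\xi\in[-M,M]$, and because the slopes tend to zero,
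\begin{align}\label{conv}
R\to1,\qquad R^{-\gamma}\to e^{-\xi},\qquad a_i(R-1)\to0\qquad\text{in }C^3([-M,M]).
\end{align}
We write $\rho_n(\xi):=a(R-1)$. On $\Omega_M$ we have $|a-Ra_i|\geq\ell$ for all $a_i\neq a$, and hence
\begin{align}\label{cone}
\Pb(x_0+\tau\bG\in E\mid\bG')=\Phi(-\rho_n(\xi)/t)+O\big(e^{-\ell^2/(2t^2)}\big)\qquad\text{on }\Omega_M.
\end{align}
Finally, with $q:=\frac{1+b}2$, Lemma~\ref{lem:moments} and Bernoulli's inequality give
\begin{align}\label{mom}
\E R^{1-\gamma}\leq\frac1{1+ct^2},\qquad \E R^{q(1-\gamma)}\leq1\qquad\text{for all }t>0.
\end{align}

\subsubsection{Estimates at each scale}

\begin{lemma}\label{lem:large}
For every $t_0\in(0,1]$ there is $C_0$, independent of $n$ and $x$, such that $D(t)\geq-C_0\mu$ for $t\geq t_0$. In case (c), $D(t)\geq-C_0\mu\,t^{-1/2}$ for $t\geq t_0$.
\end{lemma}

\begin{proof}
Write $D=D_1-D_2$, where
\begin{align*}
D_1:=\Pb(x+\tau\bG\in E)-\Pb(x_0+\tau\bG\in E),\qquad D_2:=\Pb(x+\tau\bG\in E\setminus F).
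\end{align*}
The laws of $\eta+tG$ and $a+tG$ differ by at most $d/t$ in total variation. By \eqref{psidist}, the event in $D_2$ implies that
\begin{align}\label{event}
\min_i|\eta+tG-Ra_i|\leq2dR^{1-\gamma}.
\end{align}
Given $\bG'$, this has probability at most $2kdR^{1-\gamma}/t$. Let $D(t\mid\bG')$ be the difference defining $D(t)$, with both probabilities conditioned on $\bG'$. We have shown that
\begin{align}\label{crude}
|D(t\mid\bG')|\leq\frac dt\big(1+2kR^{1-\gamma}\big).
\end{align}
The first claim follows from \eqref{mom}, \eqref{crude}, and $|D|\leq1$.

In case (c), $D_1\geq0$ on both sides of the cone, because $y\mapsto\Pb(|y+\tau G|<\alpha_{N,s}R)$ is even and decreases in $|y|$. By \eqref{mom}, $D_2\leq Cd\,t^{-3}$, which is enough if $\lambda\leq1$. Next, $|a_i||R-1|\leq\gamma|R^2-1|=2|\xi|$. So \eqref{event} forces $R^{1-\gamma}\geq\frac14$ or $t|G|+2|\xi|\geq\frac d2$. By Markov's inequality, $D_2\leq C_0(t^{-2}+t^2/d)$ for $t\geq t_0$. The second claim follows, since $\min\{t^2/d,\,d/t^3\}\leq t^{-1/2}$.
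\end{proof}

For points close to the cone, only the nearest sheet matters. Let
\begin{align*}
\Psi(Z,B):=\Phi(Z-B)-\Phi(-B)=\int_0^Z\varphi(z-B)\,dz.
\end{align*}

\begin{lemma}\label{lem:near}
Consider a sequence of points $x$ with $\lambda\to0$, and fix $M\geq1$. There are functions $g_n$, with $g_n(0)=0$ and $g_n(\xi)\to1-e^{-\xi}$ in $C^2([-M,M])$, such that, for large $n$ and all $t>0$,
\begin{align*}
\Big|D(t)-\E\Big[\Psi\Big(\frac{\lambda g_n(\xi)}t,\frac{\rho_n(\xi)}t\Big);\Omega_M\Big]\Big|\leq\frac\lambda t\Big(C_Me^{-\ell^2/(2t^2)}+C\,\Pb(\Omega_M^c)^{1-\frac1q}\Big).
\end{align*}
\end{lemma}

\begin{proof}
The contribution of $\Omega_M^c$ is estimated by \eqref{crude}, \eqref{mom}, and Hölder's inequality. On $\Omega_M$ we have $u:=\lambda R^{-\gamma}\leq C_M\lambda<1$. Let $\epsilon_i:=\psi'(a_i)\in\{\pm1\}$. The boundary points of $\{\psi>u\}$ are $a_i+\epsilon_ih_i(u)$, where $h_i(u)$ equals $u$ or $\ell_j\arcsin(u/\ell_j)$ for some $j$. Therefore
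\begin{align*}
D(t\mid\bG')=\sum_{i=1}^k\epsilon_i\Big[\Phi\Big(\frac{\eta-Ra_i-\epsilon_iRh_i(u)}t\Big)-\Phi\Big(\frac{a-Ra_i}t\Big)\Big].
\end{align*}
If $a_i\neq a$, the two arguments have the same sign, have modulus at least $\ell/t$, and differ by at most $C_M\lambda/t$. If $a_i=a$, then $\epsilon_i=1$ and $d=h_i(\lambda)$, and the term equals $\Psi(\lambda g_n(\xi)/t,\rho_n(\xi)/t)$ with
\begin{align*}
g_n(\xi):=\frac{h_i(\lambda)-Rh_i(\lambda R^{-\gamma})}\lambda.
\end{align*}
Since $\ell\geq1$, we have $h_i(\lambda v)/\lambda\to v$ in $C^2_{loc}$, and \eqref{conv} gives the convergence of $g_n$.
\end{proof}

\begin{lemma}\label{lem:small}
There is $t_0\in(0,1]$ such that $D(t)\geq\frac{\varphi_0}{4}(b-1)\mu t$ for all $t\leq t_0$, all points $x$, and all large $n$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, the inequality fails for some points $x$ and some $t=t_n\to0$. We may assume that $\lambda\to0$ or that $\lambda\geq\lambda_0$ for some $\lambda_0\in(0,1]$. Take $M=1$, and note that $\Pb(\Omega_1^c)=O(t^j)$ for every $j$. We denote by $o_*(1)$ any random variable whose product with $\chi_{\Omega_1}$ tends to zero in every $L^p$, $p<\infty$. By \eqref{conv} and Taylor's formula,
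\begin{align}\label{B}
B:=\rho_n(\xi)/t=B_0+t\,o_*(1),\qquad B_0:=\rho_n'(0)G_1.
\end{align}

\emph{Case 1: $\lambda\to0$.} Taylor's formula also gives
\begin{align*}
Z:=\frac{\lambda g_n(\xi)}t=Z_0+\frac{\lambda t}2\big(b-G_1^2+o_*(1)\big),\qquad Z_0:=\lambda g_n'(0)G_1.
\end{align*}
The variable $\Psi(Z_0,B_0)$ is odd in $G_1$ and bounded by $|Z_0|$, so its integral over $\Omega_1$ is $o(\lambda t)$. Moreover,
\begin{align*}
|\Psi(Z_0,B)-\Psi(Z_0,B_0)|&\leq|Z_0||B-B_0|=\lambda t\,o_*(1),\\
\Psi(Z,B)-\Psi(Z_0,B)&=(Z-Z_0)(\varphi_0+o_*(1)).
\end{align*}
By Lemma~\ref{lem:near}, $D(t)/(\lambda t)\to\frac{\varphi_0}2(b-1)$, a contradiction.

\emph{Case 2: $\lambda\geq\lambda_0$.} By \eqref{cone} and \eqref{B},
\begin{align}\label{half}
\Pb(x_0+\tau\bG\in E)=\tfrac12+o(t).
\end{align}
Let $f:=\ln\psi$ near $\eta$, and $p:=f'(\eta)$. The explicit form of $\psi$ and the bound $\ell\geq1$ give $(\psi')^2-\psi\psi''=1$, $\psi^2+(\psi')^2\geq1$, and $|\psi'|\leq1$. Hence
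\begin{align}\label{key}
0<-f''(\eta)=\lambda^{-2}\leq1+p^2\leq2\mu^{-2}.
\end{align}
Since $\lambda\leq\ell_i$ when $\eta\in(a_i,a_{i+1})$ and $i<k$, the first three derivatives of $\zeta\mapsto f(\eta+\lambda\zeta)$ are universally bounded on $[-\frac12,\frac12]$. For $|\xi|,|v|\leq\lambda_0/4$, put
\begin{align*}
U(\xi,v):=\gamma\ln R+f\Big(\frac{\eta+v}R\Big)-f(\eta).
\end{align*}
As $|\eta|/(\gamma\lambda)\to0$, the function $\frac{\eta+v}\lambda(R^{-1}-1)$ tends to zero in $C^3$ on this square. Thus $U$ is bounded in $C^3$, $U(0)=0$, and
\begin{align*}
\nabla U(0)=(1,p)+o(1),\qquad D^2U(0)=\operatorname{diag}(0,f''(\eta))+o(1).
\end{align*}
Let $\nu:=\nabla U(0)/|\nabla U(0)|$, let $\nu^\perp$ be a unit vector orthogonal to $\nu$, and set
\begin{align*}
V:=(G_1,G)\cdot\nu,\qquad W:=(G_1,G)\cdot\nu^\perp,\qquad S:=X-G_1^2/\gamma.
\end{align*}
These variables are independent, and $V,W$ are standard Gaussians. Outside an event of probability $o(t)$, we have $|G_1|,|G|,S\leq t^{-1/8}$. There, $x+\tau\bG\in F$ if and only if $U(\xi,tG)>0$. By Taylor's formula, and since $X\geq S$ and $\partial_\xi U(0)>0$,
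\begin{align*}
\frac{U(\xi,tG)}t\geq|\nabla U(0)|\big(V-\sqrt t\,|V|\big)+\frac t2\Lambda,\qquad
\Lambda:=\partial_\xi U(0)\,S+D^2U(0)[\nu^\perp,\nu^\perp]\,W^2-\sqrt t.
\end{align*}
For $u\in\R$, we have $\Pb(V-\sqrt t|V|>-u)=\frac12+\varphi_0u+O(\sqrt t|u|+u^2)$. Moreover, $\Lambda$ is independent of $V$ and bounded in $L^2$, and, by \eqref{key},
\begin{align*}
\E\Lambda=b+\frac{f''(\eta)}{1+p^2}+o(1)\geq b-1+o(1).
\end{align*}
Conditioning on $\Lambda$ and using \eqref{half} and \eqref{key}, we obtain
\begin{align*}
D(t)\geq\frac{\varphi_0(b-1)}{2\sqrt{1+p^2}}\,t-o(t)\geq\frac{\varphi_0(b-1)}{2\sqrt2}\,\mu t-o(t).
\end{align*}
Since $\mu\geq\lambda_0$, this is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:middle}
If $\ell\to\infty$, then $\liminf_{n\to\infty}D(t)/\mu\geq0$ for every fixed $t>0$ and every sequence of points $x$.
\end{lemma}

\begin{proof}
It suffices to consider subsequences along which $\lambda\to\lambda_*\in[0,\infty]$. The variable $\xi$ converges to $\xi_*:=tG_1+\frac b2t^2$ in probability. By \eqref{cone}, $\Pb(x_0+\tau\bG\in E)\to\frac12$.

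If $\lambda_*=0$, we let $n\to\infty$ and then $M\to\infty$ in Lemma~\ref{lem:near}. This gives
\begin{align*}
\frac{D(t)}\lambda\to\frac{\varphi_0}t\,\E(1-e^{-\xi_*})=\frac{\varphi_0}t\big(1-e^{-(b-1)t^2/2}\big)>0.
\end{align*}

If $\lambda_*=\infty$, then $\psi(\frac{\eta+tG}R)/\lambda\to1$ in probability, because $|\psi'|\leq1$ and $|\eta|/(\gamma\lambda)\to0$. Hence $D(t)\to\Pb(\xi_*>0)-\frac12>0$.

Finally, let $0<\lambda_*<\infty$. Since $\psi(a+\cdot)$ converges locally uniformly to the identity, \eqref{conv} yields
\begin{align*}
D(t)\to\Pb\big(\lambda_*+tG>\lambda_*e^{-\xi_*}\big)-\tfrac12=\E\,\Phi_0(z(\xi_*)),\qquad z(r):=\frac{\lambda_*}t(1-e^{-r}).
\end{align*}
The density $\pi_*$ of $\xi_*$ satisfies $\pi_*(r)=e^{br}\pi_*(-r)$, and $z(-r)=-e^rz(r)$. By concavity, $\Phi_0(e^rz(r))\leq e^r\Phi_0(z(r))$ for $r>0$. Therefore
\begin{equation*}
\E\,\Phi_0(z(\xi_*))\geq\int_0^\infty(e^{br}-e^r)\,\Phi_0(z(r))\,\pi_*(-r)\,dr>0.\qedhere
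\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
Suppose that, along a subsequence, \eqref{goal2} fails at some point $x$, for $w$ or for $-w$. With $t_0$ as in Lemma~\ref{lem:small},
\begin{align}\label{final}
\int_{t_0}^\infty\frac{D(t)}\mu\frac{dt}{t^{1+s}}\leq-\int_0^{t_0}\frac{D(t)}\mu\frac{dt}{t^{1+s}}\leq-\frac{\varphi_0(b-1)t_0}{4(1-s)}.
\end{align}
In case (a), the right-hand side tends to $-\infty$, whereas the left-hand side is bounded below by Lemma~\ref{lem:large}. In cases (b) and (c), Lemma~\ref{lem:large} bounds the integrand on the left from below by a fixed multiple of $-t^{-1-s_*/2}$ and of $-t^{-3/2}$, respectively. By Lemma~\ref{lem:middle} and Fatou's lemma, the lower limit of the left-hand side is nonnegative. In each case this contradicts \eqref{final}.
\end{proof}

\subsection{The threshold}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i)]
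If the claim is false, there are $N_n\to\infty$ and $s_n\to s_*$ with $N_n(1-s_n)\geq\frac{\pi^2}4+\eps$ such that $\cC_{N_n,s_n}$ is not a strict minimizer. Here $\delta_n=2\alpha_{N_n,s_n}$, and $\delta_n\to0$ by Lemma~\ref{lem:aperture}. If $s_*<1$, the same lemma gives $N_n\delta_n\to\infty$. If $s_*=1$, it gives $N_n\delta_n=(2+o(1))\sqrt{N_n(1-s_n)}$, so that $\liminf N_n\delta_n>\pi$. Both possibilities contradict Proposition~\ref{prop:crit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (ii)]
Let $N_n\to\infty$ and $N_n(1-s_n)\leq\frac{\pi^2}4-\eps$. We show that $\cC:=\cC_{N_n,s_n}$ is not a minimizer for large $n$. Omit the index $n$, and write $\alpha:=\alpha_{N,s}$ and $\theta:=m\arctan\alpha$. Since $s\to1$, Lemma~\ref{lem:aperture} shows that $m\alpha^2\to0$ and that $\theta\leq\theta_0$ for some fixed $\theta_0<\frac\pi2$. Let $\vartheta:=\arcsin(y/|x|)$ be the latitude of $x$. We remove from $\cC$ the set
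\begin{align*}
A:=\{x\::\:m|\vartheta|<\theta,\ |x|^m\cos(m\vartheta)<\cos\theta\}\subset\cC\cap B_1.
\end{align*}
By \eqref{difference} and \eqref{subL},
\begin{align}\label{gain}
P_s(\cC;B_2)-P_s(\cC\setminus A;B_2)=2L_s(A,\cC^c)-L_s(A,A^c)=\kappa\int_0^\infty\big(2J_1(\tau)-J_2(\tau)\big)\frac{d\tau}{\tau^{1+s}},
\end{align}
where $J_1(\tau):=\int_A\Pb(x+\tau\bG\notin\cC)\,dx$ and $J_2(\tau):=\int_A\Pb(x+\tau\bG\notin A)\,dx$.

Put $\omega:=\frac2m\mathcal H^{m-1}(\Sp^{m-1})$. Then $|A|\leq\omega\alpha$, and $\partial A\cap\partial\cC$ has area at most $\omega$. The rest of $\partial A$ is generated by the curve $|x|^m=\cos\theta/\cos(m\vartheta)$, whose length element is $|x|\,d\vartheta/\cos(m\vartheta)$. Its area is therefore at most
\begin{align*}
\frac{m\omega}2\int_{-\theta/m}^{\theta/m}\frac{\cos\theta}{\cos^2(m\vartheta)}\,d\vartheta=\omega\sin\theta.
\end{align*}
If $\nu_A$ is the outer normal of $A$, then $|A\setminus(A-z)|\leq\int_{\partial A}(z\cdot\nu_A)_+$ for all $z\in\R^N$. Hence
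\begin{align}\label{J2}
J_2(\tau)\leq\omega\min\{\varphi_0(1+\sin\theta_0)\tau,\ \alpha\}.
\end{align}

To bound $J_1$, fix $\delta\in(0,1)$ and $K\geq1$ such that
\begin{align*}
2(1-\delta)\int_0^K\Phi(-u)\,du>\varphi_0(1+\sin\theta_0).
\end{align*}
This is possible because $\int_0^\infty\Phi(-u)\,du=\varphi_0$. There is a fixed $\delta_1\in(0,1)$ such that, for large $n$, $A$ contains all points with
\begin{align*}
|x'|>\tfrac12,\qquad |x'|^m<1-\delta,\qquad (1-\delta_1)\alpha|x'|<|y|<\alpha|x'|.
\end{align*}
Indeed, at such points $|x|^m\leq1-\frac\delta2$ and $m|\vartheta|\geq(1-\delta_1)\theta$, so that $\cos(m\vartheta)/\cos\theta\leq1+2\delta_1/\cos\theta_0$. For $r>\frac12$ we have $|re+\tau\bG'|\leq r+\tau G_1+\tau^2|\bG'|^2$. Thus, if $|x'|>\frac12$ and $\tau\leq\alpha$,
\begin{align*}
\Pb(x+\tau\bG\notin\cC)\geq\Phi\Big(-\frac{\alpha|x'|-|y|}\tau\Big)-\alpha-m\alpha^2.
\end{align*}
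Let $\tau\leq\tau_0:=\delta_1\alpha/(2K)$, and integrate over the above points with $\alpha|x'|-|y|<K\tau$. We find
\begin{align*}
J_1(\tau)\geq\omega\tau\Big((1-\delta)\int_0^K\Phi(-u)\,du-o(1)\Big).
\end{align*}
By \eqref{J2}, there is a fixed $c>0$ such that $2J_1-J_2\geq c\,\omega\tau$ for $\tau\leq\tau_0$, while $2J_1-J_2\geq-\omega\alpha$ for all $\tau$. So \eqref{gain} is at least
\begin{align*}
\kappa\,\omega\,\tau_0^{1-s}\Big(\frac c{1-s}-\frac{2K}{\delta_1s}\Big),
\end{align*}
which is positive for large $n$.
\end{proof}

\section{Other disconnected minimizers}\label{sec:other}

\subsection{Cones with many sheets}

We find stationary cones with $k$ sheets by \emph{maximizing} a nonlocal perimeter on the sphere over the positions of the sheets. Fix $s$ and $k$, and consider the compact set
\begin{align*}
\mathcal K:=\{\bc\in[-\infty,\infty]^k\::\:c_1\leq\dots\leq c_k\}.
\end{align*}
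For $\bc\in\mathcal K$, let $I_\bc:=\bigcup_{i\text{ odd}}(c_i,c_{i+1})$, where $c_{k+1}:=\infty$. Let $\Theta$ be uniformly distributed on $\Sp^{N-1}$ and independent of $\bG$, and let $\Theta_\sigma$ be the radial projection of $\Theta+\sigma\bG/\sqrt N$ to the sphere. Denote by $Y$ and $Y_\sigma$ the last coordinates of $\sqrt N\,\Theta$ and $\sqrt N\,\Theta_\sigma$, and set
\begin{align*}
\cP_N(\bc):=\int_0^\infty\Pb(Y\in I_\bc,\ Y_\sigma\notin I_\bc)\frac{d\sigma}{\sigma^{1+s}}.
\end{align*}
We define $\cP_\infty$ by the same formula, where now $Y$ is a standard Gaussian independent of $G$ and $Y_\sigma:=(Y+\sigma G)/\sqrt{1+\sigma^2}$.

\begin{lemma}\label{lem:max}
Each $\cP_N$ attains its maximum on $\mathcal K$. Every limit point, as $N\to\infty$, of a sequence of maximizers has finite and distinct entries.
\end{lemma}

\begin{proof}
The law of $(\Theta,\Theta_\sigma)$ is rotation invariant, and the shortest arc between the two points has length at most $\pi\sigma|\bG|/\sqrt N$. By Crofton's formula (used for a related purpose in \cite{T26}), a uniformly placed arc of length $l$ meets an equator $l/\pi$ times on average. It meets a smaller sphere less often. Hence the probability in $\cP_N$ is at most $\min\{1,k\sigma\}$. As $N\to\infty$, the pair $(Y,Y_\sigma)$ converges in law to the Gaussian pair above. By dominated convergence, the functions $\cP_N$ are continuous, and $\cP_N(\bc_N)\to\cP_\infty(\bc)$ whenever $\bc_N\to\bc$. So maximizers exist, and their limit points maximize $\cP_\infty$.

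Suppose that a maximizer $\bc$ of $\cP_\infty$ has an infinite or a repeated entry. Then $I_\bc$ has fewer than $k$ boundary points. Since the Gaussian pair is exchangeable, a set and its complement have the same energy. Let $I$ be the one of $I_\bc$ and $I_\bc^c$ which contains a half-line $(r_0,\infty)$. For $r>r_0$, the set $I\setminus(r,\infty)$ has at most $k$ boundary points, so it or its complement is of the form $I_{\bc'}$. Moreover,
\begin{align*}
\frac{\cP_\infty(\bc')-\cP_\infty(\bc)}{\Pb(Y>r)}=\int_0^\infty\Big[\Pb(Y_\sigma\in I,\ Y_\sigma\leq r\mid Y>r)-\Pb(Y_\sigma\notin I\mid Y>r)\Big]\frac{d\sigma}{\sigma^{1+s}}.
\end{align*}
Conditionally on $Y>r$, we have $Y_\sigma/r\to(1+\sigma^2)^{-1/2}\in(0,1)$ in probability as $r\to\infty$. So the bracket tends to $1$. If $\sigma\leq1$ and $Y>r\geq\sqrt2|r_0|+1$, then $Y_\sigma\notin I$ implies $\sigma G\leq-1$. Thus the bracket is at least $-\min\{1,\sigma\}$ for such $r$. By Fatou's lemma, $\cP_\infty(\bc')>\cP_\infty(\bc)$ for large $r$, a contradiction.
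\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $\bc$ maximize $\cP_N$. By Lemma~\ref{lem:max}, for large $N$ its entries are bounded and separated, uniformly in $N$. Let $E$ be the cone over $\Sigma:=\{\omega\in\Sp^{N-1}:\sqrt N\omega_N\in I_\bc\}$. It has $k$ sheets, with slopes $c_i/(N-c_i^2)^{1/2}$. By the Gaussian representation of the kernel, $\cP_N(\bc)$ is a constant multiple of
\begin{align*}
\int_\Sigma\int_{\Sp^{N-1}\setminus\Sigma}\mathsf k(\omega\cdot\omega')\,d\omega'\,d\omega,\qquad\text{where}\quad\mathsf k(u):=\int_0^\infty\frac{r^{N-1}\,dr}{(1-2ru+r^2)^{\frac{N+s}2}}.
\end{align*}
The first variation of this functional at $\omega\in\partial\Sigma$ is
\begin{align*}
\text{p.v.}\int_{\Sp^{N-1}}(\chi_{\Sigma^c}-\chi_\Sigma)(\omega')\,\mathsf k(\omega\cdot\omega')\,d\omega'=H_s[E](\omega).
\end{align*}
By symmetry it is constant on each component of $\partial\Sigma$, and each component can be moved separately. Hence $E$ is stationary. Its slopes are $O(N^{-1/2})$ and their mutual distances are at least $cN^{-1/2}$, so Proposition~\ref{prop:crit} (b) applies.
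\end{proof}

\subsection{Smooth minimizers}

We need the following known facts.
\begin{enumerate}
\item[(F1)] Minimizers in a ball exist for all exterior data \cite{CRS10}. By submodularity of $P_s$, there is a largest one, and it contains every minimizer with smaller exterior data.
\item[(F2)] A sequence of minimizers in balls exhausting $\R^N$ has a subsequence converging in $L^1_{loc}$ to a minimizer, and the boundaries converge locally in the Hausdorff sense \cite{CRS10}.
\item[(F3)] The blow-ups of a minimizer at a boundary point are nontrivial minimizing cones. If one of them is a half-space, the boundary is smooth near that point \cite{CRS10,BFV14}. A nontrivial minimizing cone which is translation invariant in $N-2$ independent directions is a half-space \cite{CRS10,SV13}.
\item[(F4)] If $M\subset M'$ are minimizers in a ball and their boundaries meet inside that ball, then $M=M'$ \cite{DSV}.
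\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $E$ be one of the open cones $\{|y|<\alpha|x'|\}$ and $\{|y|>\alpha|x'|\}$, with $\alpha=\alpha_{N,s}$. Both are strict minimizers. Let $E_j\subsetneq E$ be cones of the same form with slopes $\alpha_j\to\alpha$, and let $M_j$ be the largest minimizer in $B_1$ with exterior data $E_j$. It is axially symmetric, and $M_j\subset E$ by (F1). Comparing $M_j$ with $(E\cap B_1)\cup(E_j\setminus B_1)$, we get $\limsup P_s(M_j;B_1)\leq P_s(E;B_1)$. By compactness, lower semicontinuity, and strict minimality, $M_j\to E$ in $L^1(B_1)$.

We claim that $M_j\subset E_j$. Otherwise $A:=M_j\setminus E_j\subset(E\setminus E_j)\cap B_1$ has positive measure. Let $\vartheta$ be the latitude, and let $w:=\pm(|\vartheta|-\arctan\alpha_j)$, with the sign for which $\{w>0\}=E_j^c$. For $x\in A$, the set $\{w>w(x)\}$ is the complement of a cone of the same form as $E$ and strictly smaller. By Lemma~\ref{lem:sign}, its nonlocal mean curvature is negative. Lemma~\ref{lem:cal} gives
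\begin{align*}
L_s(A,M_j\setminus A)\leq L_s(A,E_j)<L_s(A,E_j^c\setminus A)\leq L_s(A,M_j^c).
\end{align*}
By \eqref{difference}, removing $A$ from $M_j$ lowers the perimeter, which proves the claim. For $r>1$, the set $rM_j$ is then a minimizer in $B_1$ contained in $E_j$. By (F1), $rM_j\subset M_j$.

Since $M_j\neq E$, (F4) shows that $r_j:=\operatorname{dist}(0,M_j)>0$. Also $r_j\to0$, because $M_j\to E$. By (F2), a subsequence of $M_j/r_j$ converges to an axially symmetric minimizer $M$ such that
\begin{align*}
M\subset E,\qquad\operatorname{dist}(0,M)=1,\qquad rM\subset M\quad\text{for all }r\geq1.
\end{align*}

Let $T$ be a blow-up of $M$ at $x\in\partial M$. If $x'\neq0$, the axial symmetry makes $T$ translation invariant in $N-2$ directions, so $T$ is a half-space. If $x'=0$, then $T$ is axially symmetric and $T+tx\subset T$ for $t>0$. Hence $T=\{\pm y>c|x'|\}$ for some $c\in\R$. If $c\neq0$, then $T$ or its complement is strictly contained in a tangent half-space, which contradicts stationarity. So $T$ is again a half-space. By (F3), $\partial M$ is smooth.

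As $r\downarrow0$, the sets $rM$ increase to a nontrivial minimizing cone contained in $E$. By (F4), this cone is $E$. By (F2), every ray of $E$ from the origin eventually lies in $M$, and so it meets $\partial M$. It does so only once: otherwise (F4) would give $rM=M$ for some $r>1$, whereas $\operatorname{dist}(0,M)=1$. Finally, $\partial M\cap\partial E=\emptyset$, again by (F4). Thus the radial projection is a continuous bijection from $\partial M$ onto $E\cap\Sp^{N-1}$, and it is a homeomorphism by invariance of domain. The set $E\cap\Sp^{N-1}$ is an equatorial band for the first choice of $E$, and the union of two disjoint open caps for the second.
\end{proof}

\end{document}
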